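\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{url}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{corr}[thm]{Corollary}
\newtheorem{cl}[thm]{Claim}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\newenvironment{pfcl}{\par\medskip\noindent{\bf Proof of Claim:}}{\hspace*{\fill}$\diamond$\par\medskip}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\fh}{\mathfrak h}
\newcommand{\cD}{\mathcal D}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\PGL}{\operatorname{PGL}}
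\newcommand{\Comm}{\operatorname{Comm}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{Existential closedness and the $j$-function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the existential closedness conjecture for the modular $j$-function: on every free and broad subvariety of $\CC^{2n}$, the points $(z_1,\ldots,z_n,j(z_1),\ldots,j(z_n))$ with $z_1,\ldots,z_n\in\CC\smallsetminus\RR$ are Zariski dense. The theorem holds for the uniformizing map of any Fuchsian group of finite covolume, arithmetic or not, and freeness is required only of the coordinates $z_k$. The proof magnifies $j$ near the real axis, where it may be traded for an arbitrary real solution $j(gt)$ of its order three differential equation. It relies on Rado's transversal theorem, the Ax--Schanuel theorem and Ratner's classification of invariant measures. As an application, if $f_1,\ldots,f_n$ are nonconstant rational functions on an algebraic curve, no two of which are related by an element of $\GL_2(\QQ)$, then every nonconstant polynomial in $j(f_1),\ldots,j(f_n)$ assumes every complex value infinitely often.
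\end{abstract}

\maketitle

\section{Introduction}

Zilber's work on the complex exponential function~\cite{Zilber} rests on two complementary predictions. The first, Schanuel's conjecture, says that an overdetermined system of exponential equations has solutions only for an evident reason. The second says that a system which is not overdetermined always has them. Both predictions have counterparts for the modular $j$-function. The counterpart of the second is the \emph{existential closedness conjecture}, formulated by Aslanyan and Kirby~\cite{AK} following the work of Eterovi\'c and Herrero~\cite{EH}; see~\cite{Asurvey} for a survey. We prove this conjecture.

To state it, extend $j$ to the lower half-plane by Schwarz reflection. An irreducible variety $V\subseteq\CC^n\times\CC^n$, with coordinates $(z,w)$, is \emph{broad} if its projection to any $s$ of the pairs $(z_k,w_k)$ has dimension at least $s$. It is \emph{free} in the usual sense if no coordinate is constant on $V$, no two of the $z_k$ are related by an element of $\GL_2(\QQ)$, and no two of the $w_k$ are related by a modular polynomial. The conjecture asserts that a free and broad variety has points with $w_k=j(z_k)$ for all $k$. We show in Theorem~\ref{main} that such points are Zariski dense in $V$. The conditions on the $w_k$ in the definition of freeness turn out to be unnecessary, and $j$ may be replaced by the uniformizing map of any Fuchsian group of finite covolume. Existential closedness results for these more general automorphic functions were anticipated in~\cite[Section 1.1]{BCFN}.

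Two families of cases have been established before. Eterovi\'c and Herrero~\cite{EH} treated the varieties whose projection to the $z$-coordinates is dominant, and Eterovi\'c and Zhao~\cite{EZ} extended their theorem to Shimura varieties. Gallinaro~\cite{Gallinaro} treated products $L\times W$ in which $L$ is a M\"obius subvariety of the $z$-space. Equations in a single variable which also involve $j'$ and $j''$ are solved in~\cite{AEM}. For arbitrary free and broad varieties, solutions were known to exist after a change in the problem: in a differentially closed field~\cite{AEK}, or over $\CC$ with the equations relaxed to $w_k=j(g_kz_k)$ for unspecified $g_k\in\GL_2(\QQ)$~\cite{AK}. To our knowledge the conjecture itself has remained open. A system as simple as
\begin{equation}\label{sample}
j(z_2)=j(z_1)^2,\qquad j(z_1+z_2)=j(z_1)^3+1
\end{equation}
belongs to neither of the two families.

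Our strategy has a parallel in the paper of Freitag and Scanlon~\cite{FS}. They pass from the countably many functions $j(\gamma t)$, with $\gamma$ rational, to the set of all solutions of the differential equation of $j$. Using the Schwarzian derivative they identify these solutions with the functions $j(gt)$, and using functional transcendence they show that several solutions are independent unless two of them are related by a Hecke correspondence. They use this enlargement to bound intersections, and we shall use a similar one to produce them. If $f$ is real analytic, then the limits of $j\circ f$ under magnification at the real axis are solutions $j(gt)$ of the same differential equation, with $g$ real. We prove that the principle of~\cite{FS} has a topological form for such limits: if no two of $f_1,\ldots,f_N$ are related by $\GL_2(\QQ)$, then \emph{every} $N$-tuple of real solutions is a simultaneous limit of $j\circ f_1,\ldots,j\circ f_N$. With the matrices $g$ at our disposal it is easy to write down a nondegenerate solution of the limiting equations, and such a solution survives the return to $j$.

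This would suffice if all the $z_k$ could be brought to the real axis together, which in general they cannot. The remaining ingredient is a normal form. We select algebraically independent coordinates on $V$, one from each pair $(z_k,w_k)$, with as many $z$'s as possible. Maximality forces the equations belonging to the other pairs to be triangular. They can then be solved one at a time by substitution, except when the argument of $j$ is forced to be real, and that is exactly the case covered by magnification. The Ax--Schanuel theorem guarantees that the substitutions never lead into a proper subvariety.

Several of the tools have precedents in this subject. Approaching the real axis along orbits of $\SL_2(\ZZ)$ and concluding with Rouch\'e's theorem is the method of~\cite{EH}. Solving a problem for a dense set of translates by openness is the method of~\cite{AK}, and Ratner's work is applied to M\"obius subvarieties in~\cite{Gallinaro}. Our equidistribution argument follows the one introduced by Shah~\cite{Shah} for expanding curves.

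Section~\ref{basic} fixes notation and recalls the differential equation and the Ax--Schanuel theorem. In Section~\ref{ratner} we determine the limits under magnification. Section~\ref{ecsect} contains the normal form and the proof of the main theorem. The last section gives applications, together with an example showing that both half-planes are needed.

\section{Basic theory of Fuchsian uniformizers}\label{basic}

Let $\fh$ be the upper half-plane and let $G=\PSL_2(\RR)$. Throughout, $\Gamma\leq G$ is a lattice, $Y=\Gamma\backslash\fh$ is the associated smooth algebraic curve, and $J:\fh\to Y$ is the quotient map. It is surjective and has finitely many branch values. We extend it to $\CC\smallsetminus\RR$ by the rule
$$J(-z)=J(z).$$
For $\Gamma=\PSL_2(\ZZ)$ we take $Y=\CC$ and $J=j$. The Fourier coefficients of $j$ being real, our extension then agrees with Schwarz reflection.

The commensurator $\Comm(\Gamma)$ is the group of $\delta\in G$ for which $\Gamma\cap\delta\Gamma\delta^{-1}$ has finite index in both $\Gamma$ and $\delta\Gamma\delta^{-1}$. It is countable. For $\delta\in\Comm(\Gamma)$ the double coset $\Gamma\delta\Gamma$ is a finite union of cosets of $\Gamma$, and so is closed and discrete in $G$.

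\begin{defn}
Functions $f_1,\ldots,f_N$ are \emph{geodesically independent} if none of them is constant and they satisfy no identity $\pm f_k=\delta\cdot(\pm f_l)$ with $k\neq l$ and $\delta\in\Comm(\Gamma)$. The two signs are arbitrary, and the identity is understood with its denominator cleared.

Let $V\subseteq\CC^n\times Y^n$ be an irreducible algebraic variety, with coordinates $z_k$ and $w_k$. We call $V$ \emph{free} if $z_1,\ldots,z_n$ are geodesically independent on $V$. We call $V$ \emph{broad} if for each $A\subseteq\{1,\ldots,n\}$ the projection of $V$ to the coordinates $(z_k,w_k)_{k\in A}$ has dimension at least $|A|$.
\end{defn}

For the modular group, the excluded identities are those of the form $f_k=\delta\cdot f_l$ with $\delta\in\GL_2(\QQ)$. A variety which is free in the sense of the introduction is therefore free in the present sense.

We recall from~\cite{FS} how the functions $j(gt)$ arise. Let $S(\varphi)=(\varphi''/\varphi')'-\frac12(\varphi''/\varphi')^2$ be the Schwarzian derivative and put
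$$\chi(\varphi)=S(\varphi)+\frac{\varphi^2-1968\varphi+2654208}{2\varphi^2(\varphi-1728)^2}(\varphi')^2 .$$
Then $\chi(j\circ f)=S(f)$, so the local solutions of $\chi(\varphi)=0$ are the functions $j(gt)$ with $g\in\GL_2(\CC)$. The solutions with $g\in G$, which we call \emph{real}, are parametrized by $\Gamma\backslash G$. Replacing $f(t)$ by $f(x+yt)$ multiplies its Schwarzian by $y^2$. Thus a nonconstant limit of the functions $j(f(x+yt))$ as $y\to0$ satisfies $\chi(\varphi)=0$, whatever $f$ may be. In Section~\ref{ratner} we work directly with the parameter space $\Gamma\backslash G$, which has the advantage of applying to all $\Gamma$ at once.

The transcendence result that we need is due to Pila and Tsimerman~\cite{PT} for the modular group, and to Bl\'azquez-Sanz, Casale, Freitag and Nagloo~\cite[Theorem D]{BCFN} in general. Let $j_\Gamma$ denote the composite of $J$ with a nonconstant rational function on $Y$.

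\begin{thm}[Ax--Schanuel]\label{AS}
Let $D\subseteq\CC^d$ be a connected open set, and let $f_1,\ldots,f_N:D\to\fh$ be holomorphic and geodesically independent. If $r$ is the generic rank of their Jacobian matrix, then
$$\operatorname{tr.deg}_\CC\CC\bigl(f_k,\,j_\Gamma(f_k),\,j_\Gamma'(f_k),\,j_\Gamma''(f_k):1\leq k\leq N\bigr)\geq 3N+r .$$
\end{thm}

\begin{corr}\label{AScor}
Let $D\subseteq\CC^d$ be a connected open set, and let $\Psi$ be a holomorphic map from $D$ to an algebraic variety which is an immersion at some point. Let $f_1,\ldots,f_N:D\to\CC\smallsetminus\RR$ be holomorphic and geodesically independent. Then the Zariski closure of the image of $(\Psi,f_1,\ldots,f_N,J\circ f_1,\ldots,J\circ f_N)$ has dimension at least $d+N$.
\end{corr}

\begin{proof}
After changing signs we may suppose that each $f_k$ maps to $\fh$. The Zariski closure is irreducible, and its function field pulls back to a field $F$ of meromorphic functions on $D$. By Theorem~\ref{AS}, the subfield $F_0$ generated over $\CC$ by the $f_k$ and the $j_\Gamma(f_k)$ has transcendence degree at least $N+r$. The differentials of the elements of $F_0$ lie in the span of $df_1,\ldots,df_N$ over the meromorphic functions, a space of dimension $r$. Since $\Psi$ is somewhere an immersion, there are $d-r$ elements of $F$ whose differentials are linearly independent modulo this span. These elements are algebraically independent over $F_0$.
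\end{proof}

\section{Ratner's theorem and automorphic functions}\label{ratner}

Let $X=\Gamma\backslash G$, with invariant probability measure $m_X$. For $\xi\in\RR$ and $y>0$ put
$$u(\xi)=\begin{pmatrix}1&\xi\\0&1\end{pmatrix},\qquad a(y)=\begin{pmatrix}y^{1/2}&0\\0&y^{-1/2}\end{pmatrix},$$
so that $u(\xi)a(y)$ acts on $\fh$ as $t\mapsto\xi+yt$. We let these elements act on $X^N$ diagonally and on the right, and we write $U=\{u(\xi):\xi\in\RR\}$. The length of a set $B\subseteq\RR$ is denoted by $|B|$. We shall use the ergodicity of $U$ on $(X,m_X)$ and three further known results.

\begin{fact}[Ratner~\cite{Ratner}]\label{factR}
Every $U$-invariant ergodic probability measure on $X^N$ is the $H$-invariant probability measure on a closed orbit of some closed connected subgroup $H\leq G^N$ containing the diagonal copy of $U$.
\end{fact}

\begin{fact}[{see~\cite[Proposition 2.2.1]{KM96}}]\label{factH}
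If $B\subseteq\RR$ is a bounded interval of positive length and $F\in C_c(X)$, then
$$\lim_{y\to0}\frac1{|B|}\int_BF(\Gamma u(\xi)a(y))\,d\xi=\int_XF\,dm_X .$$
\end{fact}

\begin{fact}[{Kleinbock and Margulis~\cite[Proposition 3.4]{KM98}}]\label{factG}
Let $\mathcal F$ be a finite dimensional space of real analytic functions on an open interval, and let $x_0$ be a point of that interval. There are a neighbourhood of $x_0$ and constants $C,\alpha>0$ such that, for every nonzero $\varphi\in\mathcal F$, every interval $B'$ of positive length in the neighbourhood and every $\eta>0$,
\begin{equation}\label{good}
|\{x\in B':|\varphi(x)|<\eta\}|\leq C\left(\frac{\eta}{\sup_{B'}|\varphi|}\right)^{\alpha}|B'| .
\end{equation}
\end{fact}

The inequality~\eqref{good} then also holds, with the same constants, for the maximum of the absolute values of finitely many members of $\mathcal F$.

\begin{thm}\label{dense}
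Let $f_1,\ldots,f_N$ be real analytic functions with positive derivative on an open interval containing $x_0$. Suppose that they satisfy no identity $f_k=\delta\cdot f_l$ with $k\neq l$ and $\delta\in\Comm(\Gamma)$. Put
$$g_k(x,y)=u(f_k(x))\,a(yf_k'(x)).$$
Then every point of $X^N$ is the limit of $(\Gamma g_k(x_\nu,y_\nu))_{k\leq N}$ for some sequences $x_\nu\to x_0$ and $y_\nu\to0$.
\end{thm}

\begin{rem}
We have $f_k(x+yt)=g_k(x,y)\cdot(t+O(y))$, locally uniformly in $t$. The theorem therefore says that every tuple $(J(g_1t),\ldots,J(g_Nt))$ with $g_k\in G$ is a limit of magnifications of $(J\circ f_1,\ldots,J\circ f_N)$. Results of this kind on expanding curves go back to Shah~\cite{Shah}; see also~\cite{Yang}. The method is his, combined with the linearization technique of Dani and Margulis~\cite{DM}. We give a complete proof because we need the exact obstruction, with $\Comm(\Gamma)$ rather than $G$ in the hypothesis.
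\end{rem}

\begin{proof}
Let $\mathcal F$ be the span of the constant function $1$ and the entries of the matrices $g_k(x,1)^{-1}Eg_l(x,1)$, for all $k$ and $l$ and all real $2\times2$ matrices $E$. Since $g_k(x,y)=g_k(x,1)a(y)$, the entries of $g_k(x,y)^{-1}Eg_l(x,y)$ belong to $\mathcal F$ for each fixed $y$. Let $B$ be any compact interval of positive length around $x_0$ which lies in the neighbourhood given by Fact~\ref{factG}. Let $\mu_y$ be the image of normalized Lebesgue measure on $B$ under $x\mapsto(\Gamma g_k(x,y))_{k\leq N}$.

Each marginal of $\mu_y$ tends to $m_X$ as $y\to0$. To see this, divide $B$ into short intervals. On one of them, replacing $f_k'(x)$ by a nearby constant $c$ multiplies $g_k(x,y)$ on the right by $a(c/f_k'(x))$, which is close to the identity uniformly in $y$. The substitution $\xi=f_k(x)$ has nearly constant derivative there, and Fact~\ref{factH} applies.

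Consequently the averages $\frac1T\int_0^T\mu_{e^{-s}}\,ds$ converge, along some sequence $T\to\infty$, to a probability measure $\mu$ all of whose marginals are $m_X$. We shall prove that $\mu=m_X^N$. Granting this, each nonempty open subset of $X^N$ has positive $\mu_y$-measure for arbitrarily small $y$. As $B$ may be taken as short as we please, the theorem follows.

Right translation by $a(y')$ carries $\mu_y$ to $\mu_{yy'}$, so $\mu$ is invariant under all the $a(y')$. Moreover, for fixed $\xi$,
$$g_k(x,y)^{-1}g_k(x+\xi y,y)=u\!\left(\frac{f_k(x+\xi y)-f_k(x)}{yf_k'(x)}\right)a\!\left(\frac{f_k'(x+\xi y)}{f_k'(x)}\right)$$
tends to $u(\xi)$ uniformly on $B$ as $y\to0$. The substitution $x\mapsto x+\xi y$ changes $B$ by a set of length $O(y)$. Hence $\mu$ is $U$-invariant.

Fix $k\neq l$ and a double coset $\cD\subseteq\Comm(\Gamma)$ of $\Gamma$. For $\rho\geq0$ consider the closed set
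$$Z(\rho)=\{(\Gamma g_1,\ldots,\Gamma g_N):g_k^{-1}\delta g_l=u(\xi)\text{ for some }\delta\in\cD\text{ and }|\xi|\leq\rho\}.$$

\begin{cl}\label{null}
We have $\mu(Z(\rho))=0$ for every $\rho\geq0$.
\end{cl}

\begin{pfcl}
Since $Z(\rho)a(y)=Z(\rho/y)$, the measure of $Z(\rho)$ is the same for all $\rho>0$. Since $\cD$ is closed and discrete, $\bigcap_{\rho>0}Z(\rho)=Z(0)$. It is therefore enough to treat $\rho=0$. For the rest of this argument we replace $\Gamma$ and $\cD$ by their preimages in $\SL_2(\RR)$, and we write $\|\cdot\|$ for the largest absolute value of an entry of a matrix.

Fix a compact set $K\subseteq X$. There is $\eta_0>0$ such that
\begin{equation}\label{unique}
\text{if }\Gamma g_l\in K,\text{ then at most one }\delta\in\cD\text{ satisfies }\|g_k^{-1}\delta g_l-1\|<\eta_0 .
\end{equation}
Indeed, write $g_l=\gamma h$ with $\gamma\in\Gamma$ and $h$ in a fixed compact set. If $\delta$ and $\delta'$ both satisfy the inequality, then $\gamma^{-1}\delta^{-1}\delta'\gamma$ is within $O(\eta_0)$ of the identity. This element lies in $\cD^{-1}\cD$, which is a finite union of cosets of $\Gamma$ and hence discrete. For small $\eta_0$ it must be the identity.

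For fixed $y$ and $\delta=\left(\begin{smallmatrix}p&q\\r&s\end{smallmatrix}\right)\in\cD$ put $\varphi_\delta(x)=\|g_k(x,y)^{-1}\delta g_l(x,y)-1\|$. The matrix $g_k(x,y)^{-1}\delta g_l(x,y)$ is equal to
$$\begin{pmatrix}
(p-rf_k)\sqrt{f_l'/f_k'}&\dfrac{pf_l+q-f_k(rf_l+s)}{y\sqrt{f_k'f_l'}}\\[3ex]
ry\sqrt{f_k'f_l'}&(rf_l+s)\sqrt{f_k'/f_l'}
\end{pmatrix}.$$
Suppose that $y\leq1$ and that $\varphi_\delta<\eta_0$ throughout $B$. As $f_l$ is not constant, the lower right entry bounds $r$ and $s$. The upper left entry then bounds $p$, and the upper right entry bounds $q$. These bounds do not depend on $y$, so $\delta$ is confined to a fixed finite set. For each member of that set the numerator of the upper right entry is, by hypothesis, not identically zero on $B$. It follows that there is $y_0>0$ such that for $y<y_0$ no $\delta\in\cD$ has $\varphi_\delta<\eta_0$ throughout $B$.

For $0<\eta<\eta_0$ let $W_\eta$ be the open set of points of $X^N$ for which $\Gamma g_l$ is interior to $K$ and $\|g_k^{-1}\delta g_l-1\|<\eta$ for some $\delta\in\cD$. Fix $y<y_0$, and let $B_\eta$ be the set of $x\in B$ whose image lies in $W_\eta$. To each $x\in B_\eta$ attach its unique $\delta$ and the connected component $B'$ of $\{\varphi_\delta<\eta_0\}\cap B$ which contains $x$. This produces a countable family of pairs $(\delta,B')$. Each $B'$ is a proper subinterval of $B$, so $\sup_{B'}\varphi_\delta=\eta_0$, and~\eqref{good} gives
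$$|\{x\in B':\varphi_\delta(x)<\eta\}|\leq C(\eta/\eta_0)^\alpha|B'| .$$
By~\eqref{unique}, a point of $B_\eta$ lies in the interval of only one pair. Thus every interval of the family contains a point belonging to none of the others. Among three intervals with a common point, one is covered by the other two. Hence no point lies in more than two intervals of the family, and their total length is at most $2|B|$. Summing, we obtain $\mu_y(W_\eta)\leq2C(\eta/\eta_0)^\alpha$ for all $y<y_0$.

Because $W_\eta$ is open, the same bound holds for $\mu(W_\eta)$. Letting $\eta\to0$, we see that the part of $Z(0)$ on which $\Gamma g_l$ is interior to $K$ is $\mu$-null. Finally, let $K$ exhaust $X$.
\end{pfcl}

Let $Z$ be the union of the sets $Z(\rho)$ over all $k\neq l$, all $\cD$ and all integers $\rho\geq0$. This is a countable union, so $\mu(Z)=0$. Decompose $\mu$ into $U$-ergodic components. Almost every component $\mu'$ has $\mu'(Z)=0$ and, since $m_X$ is ergodic, has all its marginals equal to $m_X$. The next claim therefore finishes the proof.

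\begin{cl}
Such a component $\mu'$ is equal to $m_X^N$.
\end{cl}

\begin{pfcl}
By Fact~\ref{factR}, $\mu'$ is the invariant probability measure on an orbit $\Gamma^NgH$, where $g=(g_1,\ldots,g_N)$. In particular $\Lambda=H\cap g^{-1}\Gamma^Ng$ is a lattice in $H$. The condition on the marginals shows that $H$ projects onto each factor $G$.

Suppose that $H\neq G^N$. The Lie algebra $\mathfrak{sl}_2(\RR)$ is simple. By Goursat's lemma, there are $k\neq l$ such that the projection of the Lie algebra of $H$ to these two factors is the graph of an automorphism. This automorphism fixes the Lie algebra of $U$ pointwise, since $H$ contains the diagonal copy of $U$. The automorphism group of $\mathfrak{sl}_2(\RR)$ is $\PGL_2(\RR)$, in which the centralizer of $U$ is $U$. So there is $\xi$ with
$$h_k=u(\xi)h_lu(\xi)^{-1}\qquad\text{for all }h\in H.$$
Put $\delta=g_ku(\xi)g_l^{-1}$. The elements $g_lh_lg_l^{-1}$ with $h\in\Lambda$ form a subgroup of $\Gamma$ which has finite covolume in $G$, because $\Lambda$ is a lattice in $H$ and $H$ projects onto $G$. Conjugation by $\delta$ takes $g_lh_lg_l^{-1}$ to $g_kh_kg_k^{-1}\in\Gamma$. Hence $\delta\in\Comm(\Gamma)$. But $(g_kh_k)^{-1}\delta(g_lh_l)=u(\xi)$ for all $h\in H$, so the entire orbit lies in $Z$. This contradicts $\mu'(Z)=0$.
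\end{pfcl}

We conclude that $\mu=m_X^N$.
\end{proof}

\section{Existential closedness}\label{ecsect}

\subsection{Equations near the real axis}

Let $I$ and $Q$ be finite sets. By a \emph{box} we mean a product $D=D'\times P$, where $D'\subseteq\CC^I$ is a polydisc with real centre and $P\subseteq\fh^Q$ is a polydisc. We write its points as $(t,p)$. Its \emph{real locus} is $D_\RR=(D'\cap\RR^I)\times P$; note that $p$ remains complex.

A proper analytic subset of $D$ meets $D_\RR$ in a nowhere dense subset of $D_\RR$. Consequently, if $\Psi$ is a holomorphic map from $D$ to an algebraic variety, then $\Psi(D)$ and $\Psi(D_\RR)$ have the same Zariski closure. This closure is unchanged when $D$ is shrunk to a smaller box around any point of $D_\RR$.

\begin{prop}\label{boundary}
Let $D=D'\times P$ be a box with $I\neq\varnothing$, and let $R\subseteq Q$ be disjoint from $I$. For $k\in I$ put $f_k(t)=t_k$, and let $h_k:D\to Y$ be holomorphic. For $k\in R$ let $f_k$ be a holomorphic function on $D'$ which is real at real points. Suppose that the $f_k$ with $k\in I\cup R$ are geodesically independent. Then every point of $D_\RR$ is a limit of points $(t,p)\in D$ at which all the $f_k(t)$ are nonreal and
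\begin{equation}\label{system}
J(t_k)=h_k(t,p)\quad(k\in I),\qquad J(f_k(t))=J(p_k)\quad(k\in R).
\end{equation}
\end{prop}

\begin{proof}
It suffices to consider a dense set of points $(x,p^\circ)\in D_\RR$. After discarding countably many nowhere dense sets, we may assume the following.
\begin{enumerate}
\item The differential $df_k(x)$ is nonzero for each $k\in I\cup R$.
\item None of the relations $\pm f_k=\delta\cdot(\pm f_l)$, with $k\neq l$ and $\delta\in\Comm(\Gamma)$, holds at $x$.
\item For $k\in I$, either $h_k$ is constant or $h_k(x,p^\circ)$ is not a branch value of $J$.
\end{enumerate}
By (3), for $k\in I$ there is a holomorphic map $\tau_k$ from a neighbourhood of $(x,p^\circ)$ to $\fh$ with $J\circ\tau_k=h_k$. For $k\in R$ put $\tau_k(t,p)=p_k$. The system~\eqref{system} now reads $J(f_k(t))=J(\tau_k(t,p))$ for $k\in I\cup R$. We keep $p_k=p_k^\circ$ for $k\notin R$, and write $p_R$ for the tuple of the remaining parameters.

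By (1), there is $v\in\RR^I$ with $df_k(x)v\neq0$ for all $k$. Let $\epsilon_k$ be the sign of this number, and define linear forms on $\CC^I$ by
$$\lambda_k(\zeta)=\frac{df_k(x)\zeta}{df_k(x)v}.$$
Thus $\lambda_k(iv)=i$ for all $k$, and $\lambda_k(\zeta)=\zeta_k/v_k$ for $k\in I$.

We first solve the limiting system, in which we are free to choose the matrices. Take $g_k\in G$ with $g_k\cdot i=\tau_k(x,p^\circ)$, and consider the map
$$F(\zeta,p_R)=\bigl(g_k\cdot\lambda_k(\zeta)-\tau_k(x,p)\bigr)_{k\in I\cup R}.$$
Its source and target have the same dimension, and it vanishes at $(iv,p_R^\circ)$. Let $c_k$ be the derivative at $i$ of the M\"obius transformation $g_k$. By composing $g_k$ with rotations about $i$, we can make the $c_k$ range independently over circles of positive radius. The Jacobian determinant of $F$ at $(iv,p_R^\circ)$ is a polynomial in the $c_k$. The coefficient of $\prod_{k\in I}c_k$ in this polynomial is $\pm\prod_{k\in I}v_k^{-1}$, because $\tau_k=p_k$ for $k\in R$. A nonzero polynomial cannot vanish on a product of circles. We may therefore fix the $g_k$ so that $(iv,p_R^\circ)$ is a nondegenerate zero of $F$.

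Now apply Theorem~\ref{dense} to the functions $\varphi_k(s)=\epsilon_kf_k(x+sv)$ near $s=0$. Their derivatives are positive there, and by (2) they satisfy none of the excluded identities. We obtain $s_\nu\to0$, $y_\nu\to0$ and $\gamma_{k,\nu}\in\Gamma$ such that
$$\gamma_{k,\nu}\,u(\varphi_k(s_\nu))\,a(y_\nu\varphi_k'(s_\nu))\longrightarrow g_k\qquad(k\in I\cup R).$$
Put $t^\nu(\zeta)=x+s_\nu v+y_\nu\zeta$. By Taylor's formula,
$$\epsilon_kf_k(t^\nu(\zeta))=\varphi_k(s_\nu)+y_\nu\varphi_k'(s_\nu)\bigl(\lambda_k(\zeta)+o(1)\bigr),$$
uniformly for $\zeta$ in a small ball about $iv$. For large $\nu$ this value lies in $\fh$, and the holomorphic maps
$$F_\nu(\zeta,p_R)=\Bigl(\gamma_{k,\nu}\cdot\bigl(\epsilon_kf_k(t^\nu(\zeta))\bigr)-\tau_k(t^\nu(\zeta),p)\Bigr)_{k\in I\cup R}$$
converge to $F$ uniformly near $(iv,p_R^\circ)$. Nondegenerate zeros of holomorphic maps persist under uniform approximation. Hence, for large $\nu$, the map $F_\nu$ has a zero $(\zeta^\nu,p_R^\nu)$, and these zeros may be chosen to converge to $(iv,p_R^\circ)$. As $J$ is even and $\Gamma$-invariant, the corresponding points $(t^\nu(\zeta^\nu),p^\nu)$ solve~\eqref{system}. They converge to $(x,p^\circ)$.
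\end{proof}

\subsection{Triangular form}

Let $V\subseteq\CC^n\times Y^n$ be irreducible. In questions of algebraic dependence we regard $w_k$ as an element of the function field $\CC(V)$, by composing it with a nonconstant rational function on $Y$ which is finite at every constant coordinate $w_l$. Elements of $\CC(V)$ are algebraically independent over $\CC$ exactly when their differentials are linearly independent over $\CC(V)$.

We use Rado's theorem~\cite{Rado} in the following form. If $A_1,\ldots,A_n$ are finite subsets of a vector space, and the union of any $s$ of them spans a space of dimension at least $s$, then there are linearly independent vectors $e_1\in A_1,\ldots,e_n\in A_n$.

\begin{lem}\label{triangular}
Suppose that $V$ is broad. After a renumbering of the pairs $(z_k,w_k)$, there is $m$ with $0\leq m\leq n$ such that
\begin{enumerate}
\item $w_1,\ldots,w_m,z_{m+1},\ldots,z_n$ are algebraically independent over $\CC$, and
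\item for each $k\leq m$, the function $z_k$ is algebraic over $\CC(w_1,\ldots,w_{k-1},z_{m+1},\ldots,z_n)$.
\end{enumerate}
\end{lem}

\begin{proof}
Call a choice of one vector from each of the sets $\{dz_k,dw_k\}$ a \emph{transversal} if the $n$ chosen vectors are linearly independent. Broadness is the hypothesis of Rado's theorem, so transversals exist. Take one with as many $dz$'s as possible. Say that it consists of the $dz_k$ with $k\in I$ and the $dw_k$ with $k\in M$, where $M$ is the complement of $I$.

For $k\in M$, the vector $dz_k$ lies in the span of the transversal, as otherwise it could replace $dw_k$. So, modulo the span of the $dz_l$ with $l\in I$, we may write
$$dz_k\equiv\sum_{l\in M}c_{kl}\,dw_l\qquad(k\in M).$$
Draw an arrow from $k$ to $l$ whenever $c_{kl}\neq0$, allowing $k=l$. Suppose that the resulting directed graph on $M$ has a cycle, and let $A$ be the set of vertices of a shortest one. Any further arrow between members of $A$ would give a shorter cycle. Hence the matrix $(c_{kl})_{k,l\in A}$ has exactly one nonzero entry in each row and each column, and is invertible. Replacing $dw_k$ by $dz_k$ for all $k\in A$ then yields a transversal with more $dz$'s, which is impossible.

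The graph is thus acyclic, and we can number $M$ as $1,\ldots,m$ in such a way that $c_{kl}=0$ for $l\geq k$. This gives (1) and (2).
\end{proof}

\subsection{The main theorem}

\begin{thm}\label{main}
Let $\Gamma\leq\PSL_2(\RR)$ be a lattice, and let $V\subseteq\CC^n\times Y^n$ be irreducible, free and broad. Then
$$\{(z,w)\in V:z_k\notin\RR\text{ and }w_k=J(z_k)\text{ for }1\leq k\leq n\}$$
is Zariski dense in $V$. In particular, the existential closedness conjecture holds for the $j$-function.
\end{thm}

\begin{proof}
Number the coordinates as in Lemma~\ref{triangular}. Put $I=\{m+1,\ldots,n\}$ and $d=|I|$, and write $z_I$ for the corresponding tuple of coordinates. If $I$ were empty, then $z_1$ would be constant, contrary to freeness. So $d\geq1$.

For $0\leq k\leq m$, let $V_k$ be the Zariski closure of the projection of $V$ to the coordinates $(z_I,z_1,w_1,\ldots,z_k,w_k)$. For $k\geq1$, define $V_k'$ in the same way but with $w_k$ omitted. These varieties are irreducible. By Lemma~\ref{triangular}, we have $V_0=\CC^I$ and $\dim V_k=d+k$, the projection $V_k'\to V_{k-1}$ is dominant and generically finite, and $V_k=V_k'\times Y$.

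We shall twice use the following construction. Let $W'\to W$ be a dominant and generically finite morphism of irreducible varieties, and let $\Psi$ be a holomorphic map from a box to $W$ with Zariski dense image. Some point of the real locus is mapped into the Zariski open set over which $W'\to W$ is a finite \'etale covering. On a small box around that point, $\Psi$ lifts to a holomorphic map to $W'$. The image of the lift is Zariski dense, because $W'$ is irreducible and has the same dimension as $W$.

\begin{cl}\label{param}
For $0\leq k\leq m$ there are a set $R_k\subseteq\{1,\ldots,k\}$, a box $D_k\subseteq\CC^I\times\fh^{R_k}$, and a holomorphic map $\Psi_k:D_k\to V_k$ with Zariski dense image, whose coordinates have the following properties.
\begin{enumerate}
\item $z_I=t$.
\item If $l\in R_k$, then $w_l=J(p_l)$, while $z_l$ depends on $t$ alone and is real for real $t$.
\item If $l\leq k$ and $l\notin R_k$, then $z_l$ is nowhere real and $w_l=J(z_l)$.
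\end{enumerate}
\end{cl}

\begin{pfcl}
For $k=0$, take the inclusion of any polydisc with real centre. Let $k\geq1$ and suppose that $\Psi_{k-1}$ has been found. Shrinking its domain to a box $D$, we lift it to a map $D\to V_k'$ with Zariski dense image. In particular $z_k$ is now a holomorphic function on $D$. The functions $z_1,\ldots,z_k$ on $D$ are geodesically independent, since a relation among them would hold on $V_k'$ and hence on $V$. There are two cases.

Suppose first that $z_k$ is real throughout $D_\RR$. For fixed real $t$, it is then a real valued holomorphic function of $p$, and so is constant in $p$. Its partial derivatives with respect to $p$ vanish on $D_\RR$, and hence on $D$. Thus $z_k$ depends on $t$ alone. Put $R_k=R_{k-1}\cup\{k\}$, let a new parameter $p_k$ range over any disc in $\fh$, and put $w_k=J(p_k)$. The resulting map $\Psi_k$ has Zariski dense image in $V_k'\times Y=V_k$.

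Suppose instead that $z_k$ is nonreal at some point of $D_\RR$. Shrink $D$ around that point so that $z_k$ is nowhere real. Put $R_k=R_{k-1}$ and $w_k=J(z_k)$. This defines a map $\Psi_k:D\to V_k'\times Y=V_k$ with properties (1)--(3). It is an immersion at some point, since its coordinates include $t$ and the $J(p_l)$ with $l\in R_k$. Its coordinates also include $z_l$ and $J(z_l)$ for each of the $k-|R_k|$ indices in (3). By Corollary~\ref{AScor}, the Zariski closure of its image has dimension at least
$$(d+|R_k|)+(k-|R_k|)=d+k=\dim V_k .$$
So the image is again Zariski dense.
\end{pfcl}

Put $R=R_m$. Every coordinate of $V$ other than the $w_k$ with $k\in I$ is a coordinate of $V_m$. We may therefore choose $E\subseteq I$ such that adjoining the coordinates $w_k$ with $k\in E$ gives a dominant and generically finite morphism $V\to V_m\times Y^E$. For each $k\in E$, introduce a further parameter $p_k$, ranging over a disc in $\fh$, and put $w_k=J(p_k)$. Together with $\Psi_m$, this gives a map with Zariski dense image in $V_m\times Y^E$. We lift it to a holomorphic map
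$$\Psi:D\longrightarrow V$$
with Zariski dense image, defined on a box $D\subseteq\CC^I\times\fh^{R\cup E}$.

For $k\in I$ put $h_k=w_k\circ\Psi$, and for $k\in I\cup R$ put $f_k=z_k\circ\Psi$. The $f_k$ are geodesically independent, because $V$ is free and $\Psi(D)$ is Zariski dense. In view of (1) and (2) of Claim~\ref{param}, all the hypotheses of Proposition~\ref{boundary} are satisfied.

Let $(t,p)$ be a solution of~\eqref{system}. At the point $\Psi(t,p)$, the equation $w_k=J(z_k)$ holds for $k\in I\cup R$ by~\eqref{system}, and for all other $k$ by (3) of Claim~\ref{param}. So $\Psi(t,p)$ belongs to the set in the statement of the theorem. By Proposition~\ref{boundary}, the closure of that set in the complex topology contains $\Psi(D_\RR)$, which is Zariski dense in $V$.
\end{proof}

\begin{rem}
The proof also locates the solutions. They accumulate along $\Psi(D_\RR)$, and for $k\in I\cup R$ the sign of $\im z_k$ is the sign $\epsilon_k$ from the proof of Proposition~\ref{boundary}. If $V$ projects dominantly to the $z$-coordinates, then we may take $m=0$ and $v=(1,\ldots,1)$. All the solutions produced then have $z\in\fh^n$, as in~\cite{EH}.
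\end{rem}

\begin{rem}
Eterovi\'c~\cite{Eterovic} shows that, under the modular Schanuel and Zilber--Pink conjectures, the existence of generic solutions reduces to the existence of a Zariski dense set of solutions. Theorem~\ref{main} supplies the latter. There is also a form of the existential closedness conjecture in which the equations involve $j'$ and $j''$. We do not prove it. The derivatives become unbounded under magnification, so the limiting system lies at infinity on $V$ and Proposition~\ref{boundary} no longer applies.
\end{rem}

\section{Value distribution results}

\subsection{The two half-planes}

It is essential in Theorem~\ref{main} that the $z_k$ be allowed to lie in either half-plane.

\begin{exam}
Let $\Gamma=\PSL_2(\ZZ)$. Since $j(2i)=66^3$, there is $c$ with $0<c<1$ such that $j(z)\neq z$ whenever $|z-2i|<c$. Let $V\subseteq\CC^2\times\CC^2$ be defined by
$$(z_2-2i)(z_1+i)=c(z_1-i),\qquad w_2=z_2 .$$
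This irreducible surface is broad and meets $\fh^2\times\CC^2$. It is free, even in the sense of the introduction, because the M\"obius transformation relating $z_1$ to $z_2$ is not real and $w_1$ is unconstrained. However, $z_1\in\fh$ forces $|z_2-2i|<c$. Hence $V$ has no point with $z_1\in\fh$ and $w_2=j(z_2)$. All the solutions provided by Theorem~\ref{main} have $z_1$ in the lower half-plane.
\end{exam}

\subsection{A general intersection result}

For the modular group, Pila's Ax--Lindemann--Weierstrass theorem~\cite{Pila} says that the image under $j$ of a variety with geodesically independent coordinates lies in no proper algebraic subvariety. Our theorem shows that this image also meets every subvariety which a count of dimensions suggests it should. For $A\subseteq\{1,\ldots,n\}$, let $\pi_A$ denote the projection to the coordinates indexed by $A$.

\begin{thm}\label{product}
Let $L\subseteq\CC^n$ and $W\subseteq Y^n$ be irreducible algebraic varieties. Suppose that the coordinate functions on $L$ are geodesically independent, and that
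$$\dim\pi_A(L)+\dim\pi_A(W)\geq|A|\qquad\text{for all }A\subseteq\{1,\ldots,n\}.$$
Then the points $z\in L\cap(\CC\smallsetminus\RR)^n$ with $(J(z_1),\ldots,J(z_n))\in W$ are Zariski dense in $L$, and their images are Zariski dense in $W$.
\end{thm}

\begin{proof}
The variety $L\times W$ is free and broad. Apply Theorem~\ref{main} and project to the two factors.
\end{proof}

For instance, let $L$ be the plane $z_3=z_1+z_2$, and let $W$ be the curve given by $w_2=w_1^2$ and $w_3=w_1^3+1$. We find that the solutions of~\eqref{sample} are Zariski dense in $\CC^2$. When $L$ is a curve and $W$ is a hypersurface, the condition on dimensions is automatic, and we obtain the following.

\begin{corr}
Let $f_1,\ldots,f_n$ be nonconstant rational functions on an irreducible complex algebraic curve, no two of which are related by an element of $\GL_2(\QQ)$. Let $F$ be a nonconstant complex polynomial in $n$ variables. Then $F(j(f_1),\ldots,j(f_n))$ assumes every complex value at infinitely many points of its domain.
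\end{corr}

\begin{proof}
Let $L$ be the Zariski closure of the image of $(f_1,\ldots,f_n)$. Given $c\in\CC$, let $W$ be an irreducible component of the hypersurface $F=c$. For nonempty $A$ we have $\dim\pi_A(L)=1$ and $\dim\pi_A(W)\geq|A|-1$. Theorem~\ref{product} yields infinitely many points of $L$ which are mapped into $W$, and all but finitely many points of $L$ come from the given curve.
\end{proof}

\end{document}
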